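# A short proof of Fujita's freeness conjecture in its numerical form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be an ample Cartier divisor on a normal complex projective variety $X$ of dimension $n$, and let $x$ be a smooth point. We show that $|K_X+L|$ is free at $x$ if $(L^n)>n^n$ and $(L^d\cdot Z)\ge n^d$ for every $d$-dimensional subvariety $Z$ through $x$. The cases $n=3,4$ contain Kawamata's freeness theorems. The proof shortens and sharpens a minimization argument of OpenAI.

## Introduction

We work over $\mathbb C$. Our subject is a conjecture of Fujita.

**Conjecture 1.** *For an ample divisor $H$ on a smooth projective $n$-fold $X$, the system $|K_X+mH|$ has no base point when $m\ge n+1$, nor when $m=n$ and $(H^n)\ge2$.*

It follows from a numerical statement at one point, formulated in [K].

**Conjecture 2.** *Let $L$ be an ample Cartier divisor on a normal projective $n$-fold $X$, and let $x$ be a smooth point. If $(L^n)>n^n$, and $(L^d\cdot Z)\ge n^d$ for every subvariety $Z\ni x$ of dimension $d\ge1$, then $|K_X+L|$ is free at $x$.*

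For $n=3$, Conjecture 1 is due to Ein–Lazarsfeld [EL] and Fujita [F]. Kawamata proved Conjecture 2 for $n=3$, and its conclusion for $n=4$ when all $(L^d\cdot Z)\ge5^d$ ([K, Theorems 3.1 and 4.1]). Ye and Zhu [YZ] treated $n=5$ with the bounds $6^d$. Weaker bounds in all dimensions are found in [AS], [He], [GL] and [Ha]. The method of [K] and its successors is to cut down a log canonical center step by step, estimating its multiplicity each time.

Recently OpenAI [O] proved the first part of Conjecture 1 for all $n$ by minimizing an exponential sum over valuations and bases. The theorem of [O] concerns multiples $mH$ with $m\ge n+1$, so it does not contain the two numerical theorems of [K]. An earlier announcement of the numerical statement by Chan was withdrawn (see [O]).

Our results are these.

(1) (Theorem 3.1): Conjecture 2 holds for every $n$.

(2) (Corollaries 3.3 and 3.4): Both theorems of [K] follow, and so do both parts of Conjecture 1.

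The proof needs no theory of minimal centers, no bound for their multiplicities, no induction on their dimension and no division into cases.

The framework is that of [O]. From there we take the exponential sum, the use of flag varieties (Proposition 2.5), and the lower bound for the discrepancy (Step 0). We also take the idea of excluding a center of positive dimension by comparing a tangential variation with the Brunn–Minkowski inequality (Step 3). We make two changes, and each removes a main part of that proof.

(a) The summation formula for multiplier ideals shows that the divisor attached to a minimizer is already log canonical at $x$ (Proposition 2.4). The usual vanishing argument then applies. This replaces the rational polytopes, the isolation construction and the local lifting argument of [O].

(b) We regard sections as polynomials on an affine chart and count each basis element with its least possible degree. The average degree saved is the same number $\theta$ that forces the center to be a point. This lowers the constant from $n+1$ to $n$, and the analysis of the equality case in [O, §3] is no longer needed.

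Some other ideas are borrowed as well. Passing to a general point of the center goes back to [AS]. Our use of the summation formula is modelled on [XZ]. The exponential sum and its divisor resemble the functional of [HL] and the basis type divisors of [FO].

Section 1 collects standard tools, §2 studies the minimization problem, and §3 proves the theorem. No result of [K] or [O] is assumed.

## 1. Valuations and log canonical singularities

In this section $U$ is a smooth variety of dimension $n$. Points are closed points. For log canonical (LC) and Kawamata log terminal (KLT) pairs, the threshold $\operatorname{lct}_z$ and the multiplier ideal $\mathcal J$, see [L, Chapter 9]. Divisors may have real coefficients. We put $\mathbb N=\{0,1,\dots\}$ and write $|\beta|$ for the sum of the entries of a vector $\beta$.

**Definition 1.1.** Let $\mu:Y\to U$ be proper and birational with $Y$ smooth. Let $t_1,\dots,t_n$ be regular parameters at a point $y\in Y$ such that $K_{Y/U}=\sum\kappa_j\operatorname{div}t_j$ near $y$. A vector $w\in\mathbb R_{\ge0}^n$ defines a *monomial valuation* $v$ and its *log discrepancy* $A(v)$ by
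$$
v(f)=\min\{w\cdot\gamma : c_\gamma\ne0\}\quad\text{if }\mu^*f=\sum c_\gamma t^\gamma,\qquad A(v)=\sum(1+\kappa_j)w_j .
$$
Let $W\subset Y$ be the subvariety defined near $y$ by the $t_j$ with $w_j>0$. The *center* of $v$ is $\mu(W)$.

We write $\operatorname{Val}_z$ for the set of monomial valuations, on all such $Y$, whose center **contains** $z$. It includes the trivial valuation and the positive multiples of the divisorial valuations whose center contains $z$. One example is $\operatorname{ord}_z$, with $A(\operatorname{ord}_z)=n$.

We use the following standard properties ([JM, §§3–5]). The center and $A(v)$ depend only on $v$. The valuation is unchanged if we move $y$ to a general point of $W$ and choose the parameters of weight $0$ anew.

Given $v\in\operatorname{Val}_z$ and a log resolution of $\operatorname{div}(f_1\cdots f_h)$, give each component $E$ of the normal crossing divisor the weight $v(E)$. This defines the *retraction* $\bar v$ of $v$. It is monomial at a point over $z$ of this resolution, and satisfies $\bar v(f_i)=v(f_i)$ and $A(\bar v)\le A(v)$.

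A pair $(U,D)$ is LC at $z$ if and only if $v(D)\le A(v)$ for all $v\in\operatorname{Val}_z$. Similarly, $\operatorname{lct}_z(\mathfrak a)$ is the minimum of $A(v)/v(\mathfrak a)$ over the $v\in\operatorname{Val}_z$ with $v(\mathfrak a)>0$, and is $\infty$ if there are none. Since $\operatorname{lct}_z(f)\ge1/\operatorname{ord}_zf$ ([L, 9.5.13]), we have
$$
v(f)\le A(v)\operatorname{ord}_zf\qquad(v\in\operatorname{Val}_z).\tag{1.1}
$$

We quote three general theorems.

**Theorem 1.2** (Nadel vanishing, [L, 9.4.15]). *Let $M$ be a nef and big Cartier divisor on a smooth projective variety $V$. Let $\mathfrak a$ be a nonzero ideal with $\mathfrak a\otimes\mathcal O_V(lM)$ globally generated, and let $q>l>0$ be integers. Then $H^1(V,\mathcal O_V(K_V+M)\otimes\mathcal J(\mathfrak a^{1/q}))=0$.* $\square$

**Theorem 1.3** (Semicontinuity, [M, §4], [L, §9.5.D]). *Let $T$ be a smooth variety, and let $\mathfrak c$ be an ideal on $U\times T$ whose restrictions $\mathfrak c_t$ to the fibers $U\times\{t\}$ are nonzero. For each $c>0$, the set $\{(z,t):\operatorname{lct}_z(\mathfrak c_t)\le c\}$ is Zariski closed.* $\square$

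**Theorem 1.4** (Summation formula, [T], [JoM]). *For nonzero ideals $\mathfrak a_1,\dots,\mathfrak a_h$ on $U$ and $c>0$,*
$$
\mathcal J\big((\mathfrak a_1+\dots+\mathfrak a_h)^c\big)=\sum_{\lambda_i\ge0,\ \sum\lambda_i=c}\mathcal J(\mathfrak a_1^{\lambda_1}\cdots\mathfrak a_h^{\lambda_h}).
$$
*In particular, if nonzero functions $g_1,\dots,g_h$ generate an ideal with threshold greater than $c$ at $z$, then $(U,\sum\lambda_i\operatorname{div}g_i)$ is KLT at $z$ for some $\lambda_i\ge0$ with $\sum\lambda_i=c$.* $\square$

The first of three elementary lemmas expresses several inequalities by one threshold.

**Lemma 1.5.** *Let $\mathfrak a_1,\dots,\mathfrak a_h$ be nonzero ideals, let $a>0$, and let $0\neq u\in\mathbb Q_{\ge0}^h$. Choose a positive integer $q$ with $q/u_i\in\mathbb N$ whenever $u_i>0$, and put $\mathfrak c=\sum_{u_i>0}\mathfrak a_i^{q/u_i}$. Then $\operatorname{lct}_z(\mathfrak c)\le a/q$ if and only if some $v\in\operatorname{Val}_z$ satisfies $A(v)\le a$ and $v(\mathfrak a_i)\ge u_i$ for all $i$.*

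*Proof.* The inequalities $v(\mathfrak a_i)\ge u_i$ together say that $v(\mathfrak c)\ge q$. This gives one direction. For the other, rescale a valuation computing the threshold so that $v(\mathfrak c)=q$. $\square$

In the setting of Definition 1.1, fix a second vector $w'\in\mathbb R_{\ge0}^n$. Order the $\gamma\in\mathbb N^n$ first by $w\cdot\gamma$, then by $w'\cdot\gamma$, and then lexicographically. This is a well-ordering compatible with addition. Let $\operatorname{in}f$ be the least exponent occurring in $\mu^*f$. Then $\operatorname{in}(fg)=\operatorname{in}f+\operatorname{in}g$ and $v(f)=w\cdot\operatorname{in}f$.

**Lemma 1.6** (cf. [LM, §1]). *Let $B$ be a finite-dimensional space of regular functions on $U$, and let $\Gamma=\operatorname{in}(B\setminus\{0\})$. For each $\gamma\in\Gamma$ choose any $f_\gamma\in B$ with $\operatorname{in}f_\gamma=\gamma$. Then the $f_\gamma$ form a basis of $B$, and this basis minimizes $\sum e^{-v(f_i)}$ among all bases $(f_i)$.*

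*Proof.* The $f_\gamma$ are independent because their initial exponents differ. Hence $\Gamma$ is finite. The initial exponent of a nonzero $f\in B$ can be cancelled by subtracting a multiple of some $f_\gamma$, and repeating this reduces $f$ to $0$. Thus, for every $c$, the $f_\gamma$ with $v(f_\gamma)\ge c$ span $\{f\in B:v(f)\ge c\}$. No basis has more members in this subspace, and minimality follows. $\square$

**Lemma 1.7.** *Let $d\ge1$. For a finite set $S\subset\mathbb N^d$ put $R(S)=(d!\,\#S)^{1/d}$. Then:*

(1) $\displaystyle\sum_{\beta\in S}\Big(|\beta|+\frac d2\Big)\ge\frac d{d+1}R(S)\,\#S$.

(2) $R(S+T+\{0,1\}^d)\ge R(S)+R(T)$ *for nonempty finite sets $S,T\subset\mathbb N^d$.*

*Proof.* The set $S+[0,1]^d$ has volume $\#S$, and the left side of (1) is the integral of $|\xi|$ over it. Among subsets of $\mathbb R^d_{\ge0}$ of this volume, the simplex $\{|\xi|\le R(S)\}$ has the least such integral. Its value is the right side of (1).

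Assertion (2) is the Brunn–Minkowski inequality $\operatorname{vol}(P+Q)^{1/d}\ge\operatorname{vol}(P)^{1/d}+\operatorname{vol}(Q)^{1/d}$ for nonempty compact sets ([G]), applied to $P=S+[0,1]^d$ and $Q=T+[0,1]^d$. $\square$

## 2. General method

Let $L$ be an ample Cartier divisor on a normal projective variety $X$ of dimension $n\ge1$, and let $x$ be a smooth point. Embed $X$ by a very ample multiple $rL$, and remove a hyperplane not passing through $x$. Let $U$ be the smooth locus of the remaining affine variety.

Let $B_k$ be the space of functions on $U$ given by polynomials of degree at most $k$. Then
$$
\mathbb C=B_0\subset B_1\subset\cdots,\qquad B_kB_l\subset B_{k+l},\qquad h_k:=\dim B_k=\frac{\deg X}{n!}k^n+O(k^{n-1}).
$$
A nonzero $f\in B_k$ defines a member of $|krL|$, whose restriction to $U$ is $\operatorname{div}f$.

We start with the usual criterion for freeness.

**Proposition 2.1.** *Let $D=\sum c_i\operatorname{div}f_i$ be a finite sum with $0\ne f_i\in B_{k_i}$ and real $c_i>0$. Suppose that*

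(1) $r\sum c_ik_i<1$,

(2) *$(U,D)$ is LC at $x$,*

(3) *$v(D)=A(v)$ for a monomial valuation $v$ with center $\{x\}$.*

*Then $\mathcal O_X(K_X+L)$ has a section that does not vanish at $x$.*

*Proof.* Choose a rational $\epsilon>0$ with $r(\epsilon+\sum c_ik_i)<1$. Since $v(\mathfrak m_x)>0$, there are rational numbers $0<c_i'<c_i$ with
$$
\epsilon\, v(\mathfrak m_x)+\sum c_i'v(f_i)>A(v).
$$
Let $q$ be a common denominator of $\epsilon$ and the $c_i'$. Let $G_i\in|k_irL|$ be defined by $f_i$, and put $\mathfrak a=\mathfrak m_x^{q\epsilon}\cdot\mathcal O_X(-\sum qc_i'G_i)$. Then $\mathfrak a\otimes\mathcal O_X(lL)$ is globally generated for $l=qr(\epsilon+\sum c_i'k_i)<q$.

On $U$, the ideal $\mathcal J(\mathfrak a^{1/q})$ is nontrivial at $x$ by the displayed inequality. It is trivial on a punctured neighborhood of $x$, by (2) and because $c_i'<c_i$.

Take a projective resolution $\pi:V\to X$ that is an isomorphism over the smooth locus. By Theorem 1.2, every section of $K_V+\pi^*L$ on the subscheme defined by $\mathcal J((\mathfrak a\mathcal O_V)^{1/q})$ extends to $V$. Since $x$ is an isolated point of this subscheme, some global section is nonzero at $x$. As $X$ is normal, it gives a section of $\mathcal O_X(K_X+L)$. $\square$

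The divisor $D$ will come from the following problem, which is that of [O] up to normalization.

**Definition 2.2.** Fix $\tau>0$. For a monomial valuation $v$ put
$$
\Phi_k(v)=\min_{(f_i)}\sum_ie^{-v(f_i)},\qquad F_k(v)=e^{\tau kA(v)}\Phi_k(v),\qquad m_k=\inf_{v\in\operatorname{Val}_x}F_k(v),
$$
where $(f_i)$ runs over the bases of $B_k$. A *minimizer of degree $k$* is a $v\in\operatorname{Val}_x$ with $F_k(v)=m_k$.

Every basis has a member that does not vanish at $x$, so $\Phi_k\ge1$ on $\operatorname{Val}_x$. Using the trivial valuation for the upper bound, we get
$$
1\le m_k\le h_k.\tag{2.1}
$$
For the rest of this section fix $k\ge1$ and write $h=h_k$.

**Proposition 2.3.** *A minimizer of degree $k$ exists.*

*Proof.* The bases $(f_i)$ of $B_k$ are parametrized by a variety. Resolve $\operatorname{div}(f_1\cdots f_h)$ over its generic point, spread the resolution over an open set, and continue on the complement by Noetherian induction. This gives each basis a log resolution $\mu:Y\to U$ on which the coefficients of $K_{Y/U}$ and of the $\mu^*\operatorname{div}f_i$ are bounded independently of the basis.

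By retraction, for each basis we need only consider valuations that are monomial at a point of its $Y$ over $x$, in parameters adapted to the normal crossing divisor. For these, $A(v)$ and the $v(f_i)$ are linear forms in $w\in\mathbb R^n_{\ge0}$ with bounded integer coefficients. So only finitely many functions
$$
w\mapsto\sum_ie^{\tau kA(v)-v(f_i)}
$$
occur. Each is continuous and at least $e^{\tau k|w|}$, and therefore attains its minimum. $\square$

**Proposition 2.4.** *Let $v$ be a minimizer of degree $k$, and let $(f_i)$ be any basis computing $\Phi_k(v)$. Put*
$$
p_i=\frac{e^{-v(f_i)}}{\Phi_k(v)},\qquad D=\frac1{\tau k}\sum_ip_i\operatorname{div}f_i .
$$
*Then $v(D)=A(v)$, and $(U,D)$ is LC at $x$.*

*Proof.* Rescaling $v$ shows that the function $s\mapsto\sum_ie^{s(\tau kA(v)-v(f_i))}$, $s>0$, has a minimum at $s=1$. Its derivative there vanishes, which says that $v(D)=A(v)$.

Let $v'\in\operatorname{Val}_x$. We claim that for all $\epsilon\ge0$,
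$$
m_k\le e^{\tau k(A(v)+\epsilon A(v'))}\sum_ie^{-v(f_i)-\epsilon v'(f_i)}.\tag{2.2}
$$
Equality holds at $\epsilon=0$. Differentiating there gives $v'(D)\le A(v')$, so the claim implies that $(U,D)$ is LC at $x$.

To prove (2.2), take rational numbers
$$
a>A(v)+\epsilon A(v'),\qquad 0\le u_i\le v(f_i)+\epsilon v'(f_i).
$$
By continuity it suffices to show that $m_k\le e^{\tau ka}\sum e^{-u_i}$. For $u=0$ this follows from (2.1). Otherwise form $q$ and $\mathfrak c$ as in Lemma 1.5 from the ideals $(f_i)$. By that lemma it suffices to show that $\operatorname{lct}_x(\mathfrak c)\le a/q$.

If this fails, Theorem 1.4 gives $\lambda_i\ge0$ with sum $a/q$ such that $\Delta=\sum_{u_i>0}\lambda_i(q/u_i)\operatorname{div}f_i$ is KLT at $x$. Then
$$
a>A(v)+\epsilon A(v')\ge v(\Delta)+\epsilon v'(\Delta)\ge q\sum\lambda_i=a,
$$
a contradiction. $\square$

The next statement allows us to test minimality at points other than $x$.

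**Proposition 2.5.** *There are countably many closed subsets of $U$, none containing $x$, such that $F_k\ge m_k$ on $\operatorname{Val}_z$ for every $z$ outside their union.*

*Proof.* Take rational numbers $a>0$ and $u_1\ge\dots\ge u_h\ge0$. Let $C(a,u)$ be the set of $z\in U$ for which some $v\in\operatorname{Val}_z$ and some basis $(f_i)$ satisfy $A(v)\le a$ and $v(f_i)\ge u_i$ for all $i$.

We show that $C(a,u)$ is closed. For $u=0$ it is $U$. Otherwise, attach to a complete flag $V_1\subset\dots\subset V_h=B_k$ the ideals $\mathfrak a_i=V_i\cdot\mathcal O_U$. Since the $u_i$ are nonincreasing, a basis with $v(f_i)\ge u_i$ exists if and only if a flag with $v(\mathfrak a_i)\ge u_i$ exists. By Lemma 1.5 and Theorem 1.3, $C(a,u)$ is the projection of a closed subset of the product of $U$ with the flag variety. The flag variety is projective, so $C(a,u)$ is closed.

Let $z$ lie outside all those $C(a,u)$ that do not contain $x$. Let $v\in\operatorname{Val}_z$, and order a basis computing $\Phi_k(v)$ so that $v(f_1)\ge\dots\ge v(f_h)$. Whenever $a>A(v)$ and $u_i\le v(f_i)$, we have $z\in C(a,u)$. Hence $x\in C(a,u)$, and so $m_k\le e^{\tau ka}\sum e^{-u_i}$. Now let $a\to A(v)$ and $u_i\to v(f_i)$. $\square$

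## 3. Smooth point of an $n$-fold

**Theorem 3.1.** *Let $L$ be an ample Cartier divisor on a normal projective variety $X$ of dimension $n\ge1$, and let $x$ be a smooth point. Suppose that*

(1) *$(L^d\cdot Z)\ge n^d$ for every subvariety $Z\ni x$ of dimension $d\ge1$,*

(2) $(L^n)>n^n$.

*Then $x$ is not a base point of $|K_X+L|$.*

*Proof.* We keep the notation of §2 and put
$$
\rho=rn,\qquad\tau=\frac\rho{n+1},\qquad k_0=\rho^n+n,\qquad\delta=\deg X .
$$
The hypotheses say that $\deg Z\ge\rho^d$ and $\delta>\rho^n$.

*Step 0. There is $a>0$ such that $\tau kA(v)\ge a$ for all large $k$ and all minimizers $v$ of degree $k$.*

The multiplicity of a divisor is at most its degree, so $\operatorname{ord}_xf\le\delta k$ for $0\ne f\in B_k$. By (1.1),
$$
m_k=F_k(v)\ge h_ke^{-\delta kA(v)}.
$$

For an upper bound, take a basis $(f_i)$ of $B_k$ as in Lemma 1.6 for the valuation $\operatorname{ord}_x$. The numbers $\xi_i=\frac1k\operatorname{ord}_xf_i-n\tau$ are bounded independently of $k$. By Lemma 1.7(1), their mean is at least
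$$
\frac n{n+1}\cdot\frac{(n!\,h_k)^{1/n}}k-\frac n{2k}-n\tau,
$$
which tends to $\frac n{n+1}(\delta^{1/n}-\rho)>0$. Since $e^{-\epsilon\xi_i}=1-\epsilon\xi_i+O(\epsilon^2)$ uniformly, there are fixed $\epsilon,\eta>0$ such that, for all large $k$,
$$
m_k\le F_k\Big(\frac\epsilon k\operatorname{ord}_x\Big)=\sum_ie^{-\epsilon\xi_i}\le h_ke^{-\eta}.
$$
Comparing the two bounds, we may take $a=\tau\eta/\delta$.

*Step 1. There are $N\ge1$ and a minimizer $v$ of degree $N$ such that*
$$
\theta:=\sum_{k=0}^{N-1}\frac{\Phi_k(v)}{\Phi_N(v)}>\frac N{n+1}+k_0+1.\tag{3.1}
$$

Since $a>0$, we can choose $\nu>n$ so close to $n$ that
$$
I:=\int_0^1s^\nu e^{a(1-s)}\,ds>\frac1{n+1}.
$$
By (2.1), the positive sequence $m_k/k^\nu$ tends to $0$. Hence there are arbitrarily large $N$ with $m_k/k^\nu\ge m_N/N^\nu$ for $1\le k\le N$.

For such an $N$, let $v$ be a minimizer of degree $N$. Then $F_k(v)\ge m_k\ge(k/N)^\nu F_N(v)$. If $N$ is large, Step 0 gives
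$$
\frac{\Phi_k(v)}{\Phi_N(v)}\ge\Big(\frac kN\Big)^\nu e^{\tau(N-k)A(v)}\ge\Big(\frac kN\Big)^\nu e^{a(1-k/N)}\qquad(1\le k\le N).
$$
Thus $\theta/N$ is at least a Riemann sum for $I$, and (3.1) holds once $N$ is large enough. We fix such $N$ and $v$.

*Step 2. Choice of a basis.*

Let $\mu:Y\to U$ and $W$ be as in Definition 1.1 for $v$. Let $Z=\mu(W)\ni x$ be the center, and let $d=\dim Z\ge0$.

Take a very general point $y\in W$ and put $z=\mu(y)$. Then $Z$ is smooth at $z$, the map $W\to Z$ is smooth at $y$, and every component of $K_{Y/U}$ through $y$ contains $W$. The conclusion of Proposition 2.5 for $k=N$ also holds at $z$, because a closed set that misses $x$ cannot contain $Z$.

Choose $g_1,\dots,g_d\in B_1$ that restrict to regular parameters of $Z$ at $z$. Their pullbacks and the parameters of positive weight have independent differentials at $y$. Complete these functions to regular parameters
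$$
t_1,\dots,t_{n-d},\ g_1,\dots,g_d
$$
at $y$. Write exponents as $\gamma=(\alpha,\beta)\in\mathbb N^{n-d}\times\mathbb N^d$. The $g_j$ have weight $0$, so we write the weight of $\gamma$ as $w\cdot\alpha$. Order the exponents by $w\cdot\alpha$, then by $|\beta|$, and then lexicographically.

Put $\Gamma_k=\operatorname{in}(B_k\setminus\{0\})$. These sets increase with $k$, and by Lemma 1.6,
$$
\Gamma_k+\Gamma_l\subset\Gamma_{k+l},\qquad\Phi_k(v)=\sum_{(\alpha,\beta)\in\Gamma_k}e^{-w\cdot\alpha}.\tag{3.2}
$$

For $\gamma\in\Gamma_N$, let $k_\gamma$ be the **least** $k$ with $\gamma\in\Gamma_k$, and choose $f_\gamma\in B_{k_\gamma}$ with $\operatorname{in}f_\gamma=\gamma$. By Lemma 1.6, the $f_\gamma$ form a basis computing $\Phi_N(v)$. Put $p_\gamma=e^{-w\cdot\alpha}/\Phi_N(v)$, so that $\sum p_\gamma=1$. Each $\gamma$ lies in exactly $N-k_\gamma$ of the sets $\Gamma_0,\dots,\Gamma_{N-1}$. Therefore
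$$
\sum_{\gamma\in\Gamma_N}p_\gamma k_\gamma=N-\theta.\tag{3.3}
$$

*Step 3. The center of $v$ is $\{x\}$.*

Suppose that $d\ge1$. We bound $\sum p_\gamma|\beta|$ from above by minimality and from below by counting.

Let $v_\epsilon\in\operatorname{Val}_z$ be obtained from $v$ by giving each $g_j$ the weight $\epsilon\ge0$. Then $A(v_\epsilon)=A(v)+d\epsilon$. A term of $\mu^*f_\gamma$ with exponent $(\alpha',\beta')$ has either $w\cdot\alpha'=w\cdot\alpha$ and $|\beta'|\ge|\beta|$, or $w\cdot\alpha'>w\cdot\alpha$. In the second case the difference is bounded away from $0$, since only finitely many weights lie in a bounded interval. Hence $v_\epsilon(f_\gamma)=w\cdot\alpha+\epsilon|\beta|$ for small $\epsilon$.

By the choice of $z$,
$$
1\le\frac{F_N(v_\epsilon)}{F_N(v)}\le e^{\tau Nd\epsilon}\sum_\gamma p_\gamma e^{-\epsilon|\beta|}.
$$
The right side equals $1$ at $\epsilon=0$, so its derivative there is nonnegative:
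$$
\sum_\gamma p_\gamma|\beta|\le d\tau N.\tag{3.4}
$$

Next let $T_k=\{\beta:(0,\beta)\in\Gamma_k\}$. If $f|_Z\ne0$, the part of $\mu^*f$ of weight $0$ is its restriction to $W$. This is the expansion of $f|_Z$ in $g_1,\dots,g_d$. Thus $T_k$ contains all initial exponents of the space $B_k|_Z$, and $\#T_k\ge\dim(B_k|_Z)$.

For general $l_0,\dots,l_d\in B_1$, the field $\mathbb C(Z)$ has degree $\deg\overline Z\ge\rho^d$ over $\mathbb C(l_1,\dots,l_d)$, and $l_0$ is a primitive element. So for $i\in\mathbb N$ the products $l_0^{j_0}\cdots l_d^{j_d}$ with $j_0<\rho^d$ and $j_1+\dots+j_d\le i$ are linearly independent on $Z$. They lie in $B_{i+\rho^n}$, and their number is $\rho^d\binom{i+d}d\ge(\rho i)^d/d!$. Therefore
$$
R(T_{i+\rho^n})\ge\rho i.\tag{3.5}
$$
Also $\{0,1\}^d\subset T_d$, as one sees from the products of distinct $g_j$.

Fix $\alpha$, and put $S_k=\{\beta:(\alpha,\beta)\in\Gamma_k\}$ and $R=R(S_N)$. If $k=N-k_0-i\ge0$ with $i\ge1$, then (3.2) gives
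$$
S_k+T_{i+\rho^n}+\{0,1\}^d\subset S_N .
$$
By Lemma 1.7(2) and (3.5), either $S_k$ is empty or $R(S_k)\le R-\rho i$. Summing over $i\ge1$ and then using Lemma 1.7(1), we get
$$
\sum_{0\le k<N-k_0}\#S_k\le\frac1{d!}\int_0^{R/\rho}(R-\rho s)^d\,ds=\frac{R\,\#S_N}{(d+1)\rho}\le\frac1{d\rho}\sum_{\beta\in S_N}\Big(|\beta|+\frac d2\Big).
$$
There are at most $k_0$ further indices $k<N$, and each has $\#S_k\le\#S_N$. Hence
$$
\sum_{k=0}^{N-1}\#S_k\le\sum_{\beta\in S_N}\Big(\frac{|\beta|}{d\rho}+k_0+1\Big).
$$
Multiply by $e^{-w\cdot\alpha}/\Phi_N(v)$ and sum over $\alpha$. By (3.2) and (3.4),
$$
\theta\le\frac1{d\rho}\sum_\gamma p_\gamma|\beta|+k_0+1\le\frac N{n+1}+k_0+1 .
$$
This contradicts (3.1). So $d=0$ and $Z=\{x\}$.

*Step 4. Conclusion.*

Put $D=\frac1{\tau N}\sum p_\gamma\operatorname{div}f_\gamma$. By Proposition 2.4, $(U,D)$ is LC at $x$ and $v(D)=A(v)$. By Step 3, the center of $v$ is $\{x\}$. By (3.3) and (3.1),
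$$
r\sum_\gamma\frac{p_\gamma}{\tau N}\,k_\gamma=\frac{n+1}n\cdot\frac{N-\theta}N<1 .
$$
Proposition 2.1 now proves the theorem. $\square$

**Remark 3.2.** If all $(L^d\cdot Z)\ge(n+1)^d$, as in [O] and in Kawamata's 4-fold theorem, then Step 0 can be omitted. Take $\rho=r(n+1)$ and $\frac{rn}{n+1}<\tau<r$. Steps 3 and 4 then need only $\theta>\frac\tau\rho N+k_0+1$ and $\theta>(1-\frac\tau r)N$. Both coefficients of $N$ are less than $\frac1{n+1}$, so Step 1 supplies these inequalities with $a=0$ and $\nu$ close to $n$.

**Corollary 3.3** ([K, Theorems 3.1 and 4.1]). *Let $L$ be an ample Cartier divisor on a normal projective $n$-fold $X$, and let $x$ be a smooth point. Let $\sigma_1,\dots,\sigma_n$ be positive numbers with $(L^d\cdot Z)\ge\sigma_d^{\,d}$ for all $d$-dimensional subvarieties $Z\ni x$. Then $|K_X+L|$ is free at $x$ in each of the following cases:*

(1) *$n=3$, $\sigma_1\ge3$, $\sigma_2\ge3$ and $\sigma_3>3$;*

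(2) *$n=4$ and $\sigma_d\ge5$ for all $d$.*

*In (2) it is enough that $\sigma_1,\sigma_2,\sigma_3\ge4$ and $\sigma_4>4$.* $\square$

**Corollary 3.4.** *Conjecture 1 holds in every dimension.*

*Proof.* Apply Theorem 3.1 to $L=mH$ at each point. We have $(L^d\cdot Z)\ge m^d\ge n^d$, and $(L^n)=m^n(H^n)>n^n$ in both cases of the conjecture. $\square$
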